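\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\lra}{\leftrightarrows}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}

\title{Optimal Tree Covers and Roundtrip Spanners for Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chechik and Lifshitz recently proved that every directed graph with nonnegative weights has a $k$-strong tree cover, and a tree cover of roundtrip stretch $2k$, in which each vertex has expected overlap $O(kn^{1/k})$.

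We reduce the overlap to $O(n^{1/k}+\log n)$ and the roundtrip stretch to $2k-1$. The overlap bound improves on the Thorup--Zwick cover even for undirected graphs. We show that in directed graphs the term $\log n$ is necessary for every finite stretch. The term $n^{1/k}$ is necessary under the girth conjecture.

For spanners we also remove the logarithmic term. For every $k$, every directed graph with nonnegative weights has a $(2k-1)$-roundtrip spanner with $O(n^{1+1/k})$ edges, matching the greedy bound for undirected graphs. In particular, linear size suffices for roundtrip stretch $O(\log n)$.
\end{abstract}

\section{Introduction}

A \emph{tree cover} represents the distances of a graph by subtrees, so that each pair of vertices has a short path in some tree. Its cost is measured by the \emph{overlap} of a vertex, the number of trees containing it. Building on the sparse partitions of Awerbuch and Peleg~\cite{AP}, Thorup and Zwick~\cite{TZ} obtained stretch $2k-1$ and expected overlap $O(kn^{1/k})$ for undirected graphs. The union of their trees is larger by a factor of $k$ than the greedy spanner, which has $O(n^{1+1/k})$ edges~\cite{ADDJS}.

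For directed graphs, one measures the error against the \emph{roundtrip distance} $\dist_G(u\lra v)=\dist_G(u\to v)+\dist_G(v\to u)$ of Cowen and Wagner~\cite{CW}. Trees are replaced by \emph{tree-pairs}, each the union of an in-tree and an out-tree with a common root. Roditty, Thorup, and Zwick~\cite{RTZ} constructed covers and spanners of roundtrip stretch $2k+\eps$. Cen, Duan, and Gu~\cite{CDG} obtained spanners of roundtrip stretch $2k-1$ with $O(kn^{1+1/k}\log n)$ edges.

The best previous bounds are due to Chechik and Lifshitz~\cite{CL}. They say that a subgraph $H$ gives the ordered pair $(u,v)$ \emph{$k$-strong stretch} if
\begin{equation}\label{eq:strong}
\dist_H(u\to v)\le \dist_G(u\to v)+(k-1)\dist_G(u\lra v).
\end{equation}
With expected overlap $O(kn^{1/k})$, their cover gives every ordered pair $k$-strong stretch in some tree-pair, and every pair roundtrip stretch $2k$ in some tree-pair. Its union is a $(2k-1)$-roundtrip spanner with $O(kn^{1+1/k})$ edges.

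\paragraph{Main problem.}
These bounds exceed the girth lower bound by a factor of $k$. What is the right overlap for directed tree covers, and can roundtrip spanners be as sparse as undirected spanners?

\subsection{Our Results}

All graphs have $n$ vertices and nonnegative edge weights. All hidden constants are absolute, so in particular they do not depend on $k$.

\paragraph{Tree covers.}
Our main theorem strengthens both covers of~\cite{CL}.

\begin{theorem}[Tree Cover]\label{thm:cover}
For every integer $k\ge1$ and every directed graph $G$, one can sample in polynomial time a collection of tree-pairs in which every vertex has expected overlap $O(n^{1/k}+\log n)$. For all $u,v$ at finite roundtrip distance, the collection always contains
\begin{enumerate}
\item[(i)] a tree-pair giving $(u,v)$ $k$-strong stretch, and
\item[(ii)] a tree-pair $T$ with $\dist_T(u\lra v)\le(2k-1)\dist_G(u\lra v)$.
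\end{enumerate}
\end{theorem}

The overlap is always $O(kn^{1/k})$. It is asymptotically smaller whenever $k\to\infty$ and $k=o(\log n)$, and it saves the full factor of $k$ when $k\le\ln n/\ln\ln n$. Neither term can be dropped.

\begin{theorem}[Lower Bounds]\label{thm:lower}
\leavevmode
\begin{enumerate}
\item[(a)] For every $k$ and every power of two $n$, there is a directed graph on which each of (i) and (ii) forces average overlap at least $\frac12\log_2n$.
\item[(b)] If some undirected graph has $n$ vertices, $m$ edges and girth greater than $2k$, then there is a directed graph on which each of (i) and (ii) forces average overlap at least $m/(2n)$.
\end{enumerate}
\end{theorem}

Thus $\Theta(n^{1/k}+\log n)$ is the right answer for all $k$, provided Erd\H{o}s's girth conjecture holds with a constant independent of $k$. For $k\ge\ln n/\ln\ln n$, no conjecture is needed.

\paragraph{Spanners.}
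A spanner can reuse edges across scales, which lets it avoid the logarithmic term.

\begin{theorem}[Spanner]\label{thm:spanner}
For every integer $k\ge1$, every directed graph has a subgraph with $O(n^{1+1/k})$ edges that satisfies~\eqref{eq:strong} for all pairs at finite roundtrip distance. In particular, it is a $(2k-1)$-roundtrip spanner.
\end{theorem}

\paragraph{Distance oracles and undirected graphs.}
The paths in Theorem~\ref{thm:cover} pass through the roots. Hence a query $(u,v)$ can be answered by scanning the tree-pairs of $u$ and looking up $v$ in each. In an undirected graph, the in-tree and the out-tree can be chosen equal. This gives the following.

\begin{corollary}
Every directed graph has a path-reporting distance oracle with $k$-strong stretch, expected size $O(n^{1+1/k}+n\log n)$, and expected query time $O(n^{1/k}+\log n)$. Every undirected graph has a cover by subtrees with stretch $2k-1$ and expected overlap $O(n^{1/k}+\log n)$.
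\end{corollary}

We do not match the $\widetilde O(\min\{mn,n^{2.5}\})$ construction time of~\cite{CL}. As in that paper, our overlap bounds hold in expectation for each vertex.

\subsection{Related Work}

\paragraph{Removing the factor $k$.}
For undirected distance oracles that do not report paths, Chechik~\cite{Che} achieved stretch $2k-1$ and size $O(n^{1+1/k})$. Elkin and Shabat~\cite{ES1} gave undirected covers by subtrees with average overlap $O(n^{1/k})$ and stretch $O(k\log\log n)$. They recently obtained stretch $2k+\eps$ with $O(\eps^{-1}kn^{1/k}\log^2n)$ spanning trees in total~\cite{ES2}.

\paragraph{Techniques we build on.}
Clustering by exponential shifts is due to Miller, Peng, and Xu~\cite{MPX}, and was applied to spanners in~\cite{MPVX,EN}. Charging scales to a telescoping measure of growth is familiar from~\cite{FRT,MN}, and our choice of roots follows Cohen's least-element lists~\cite{Coh}. Section~\ref{sec:narrow} combines the capped ball growing of Cen, Duan, and Gu~\cite{CDG} with random radii~\cite{LS}, the stable lotteries of Cheng et al.~\cite{CJMW}, and the separate treatment of the two directions from~\cite{HJVX,CL}. Section~\ref{sec:spanner} uses contraction as in~\cite{RTZ,CDG} and Bodwin's count of branching triples~\cite{Bod}. Its rerouting step is similar in spirit to cluster aggregation~\cite{BCF}. We prove everything we need from these works.

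\section{Preliminaries}

We treat strongly connected components separately, so we assume that $G$ is strongly connected and $n\ge2$. Write $d(u,v)=\dist_G(u\lra v)$. Fix simple shortest paths $P_{uv}$ \emph{consistently}, so that every subpath of a chosen path is itself chosen. An infinitesimal perturbation of the weights achieves this.

For each pair $u\ne v$, let $C_{uv}$ be the closed walk $P_{uv}P_{vu}$, of length $|C_{uv}|=d(u,v)$. The word \emph{cycle} refers to these walks. We identify walks with their vertex sets when convenient. A cycle $C_{uv}$ is \emph{covered} if (i) and (ii) of Theorem~\ref{thm:cover} hold for $(u,v)$ and for $(v,u)$.

For $w\in Y\subseteq V$, let $T(w,Y)$ be the union of a shortest-path in-tree and a shortest-path out-tree of $G[Y]$, both rooted at $w$. As in~\cite{CL}, the two trees may have different vertex sets.

\begin{lemma}\label{lem:route}
Let $T=T(w,Y)$ and $r=d(u,v)$, and suppose that $\dist_{G[Y]}(w\lra x)\le R$.
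\begin{enumerate}
\item[(a)] If $x\in P_{uv}\subseteq Y$, then $\dist_T(u\to v)\le\dist_G(u\to v)+R$.
\item[(b)] If $x\in C_{uv}\subseteq Y$, then $\dist_T(u\to v)\le\dist_G(u\to v)+R+r$ and $\dist_T(u\lra v)\le2R+2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow $C_{uv}$ from $u$ to $x$, go to $w$ and back, and follow $C_{uv}$ on to $v$. Apart from the detour, this walk is $P_{uv}$ in case (a), and contains at most one extra turn around $C_{uv}$ in case (b). In case (b), both $u$ and $v$ are also within roundtrip distance $R+r$ of $w$ in $G[Y]$. The tree paths to and from $w$ are no longer than these walks.
\end{proof}

\subsection{Shifted Clusters}\label{sec:shift}

Let $\cC$ be a family of cycles with positive \emph{nominal lengths} $\ell(C)$. A \emph{chain} from $x$ to $y$ is a sequence of cycles of $\cC$ in which the first contains $x$, the last contains $y$, and consecutive cycles intersect. Let $D(x,y)$ be the least total nominal length of such a chain, with $D(x,x)=0$. Put $D(w,C)=\min_{x\in C}D(w,x)$.

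Fix $\mu>0$, and give the vertices independent \emph{shifts} $\theta_w$ with $\Pr[\theta_w\le x]=\exp(-e^{-x})$. Equivalently, the variables $e^{-\theta_w}$ are exponential with mean $1$. Define
\[
\sigma_w(y)=\theta_w-\mu D(w,y),\qquad F(y)=\max_w\sigma_w(y),\qquad Z(y)=\sum_we^{-\mu D(w,y)}.
\]
We call $\sigma_w(y)$ the \emph{score} of $w$ at $y$, and the vertex attaining $F(y)$ the \emph{winner} at $y$. The \emph{value} of a cycle $C$ is $\max_{x\in C}F(x)$, and the vertex whose score attains it is the \emph{center} of $C$. Ties between different vertices have probability zero. Note that $1\le Z(y)\le n$ and $|F(x)-F(y)|\le\mu D(x,y)$.

\begin{lemma}\label{lem:shift}
\leavevmode
\begin{enumerate}
\item[(a)] If $w$ is the center of $C$, then $F(w)=\theta_w$. Every cycle on a shortest chain from $w$ to $C$ has center $w$ and value at least that of $C$.
\item[(b)] If $w$ is the center of $C$ and $y\in C$, then $\sigma_w(y)\ge F(y)-\mu\ell(C)$.
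\item[(c)] For all $w,y$ and $t\le\mu D(w,y)<\infty$, we have $\Pr[\theta_w-t\ge F(y)]\le e^{-t}/Z(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex that beats $w$ at $w$ itself, or on a cycle of the chain, also beats $w$ on $C$ by following the rest of the chain. The score of $w$ only decreases along the chain. This proves (a). For (b), $\sigma_w(y)$ is at least the value of $C$ minus $\mu\ell(C)$. For (c), comparing independent exponential variables shows that $\theta_w-t$ exceeds the scores of all other vertices with probability $e^{-t}/(e^{-t}+Z(y)-e^{-\mu D(w,y)})$.
\end{proof}

\section{Technical Overview}

\paragraph{Where the factor $k$ comes from.}
In a sampling hierarchy, a vertex pays $n^{1/k}$ at each of $k$ levels. But a tree that is expensive for a vertex should reveal fast growth around that vertex, and the total growth is at most $n$. We exploit this by computing shifted clusters for increasing values of $\mu$, deleting cycles as they are covered.

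Deletions increase chain distances, so $Z(y)$ only decreases. If a long cycle through $y$ stays uncovered, then its center is far away. We show that this is unlikely unless $Z(y)$ has just dropped sharply. As a result, the costs of the expensive steps form a geometric series with sum $O(n^{1/k})$. The cheap steps share their roots and cost $O(\log n)$ in total.

\paragraph{Exact stretch.}
Some cycles are set aside because they would become too expensive. They are grouped into \emph{windows} of nearly equal length, and each vertex meets $O(1)$ windows in expectation. A separate carving procedure covers one window with the exact stretch, at cost $O(n^{1/k})$.

\paragraph{Linear-size spanners.}
We cannot simply contract the clusters of earlier scales, because a directed path may cross many of them and their errors add up. Instead, we cross them along exact shortest paths, and merge most of the paths that meet in one cluster. Few paths then cross each cluster, and the union of few shortest paths has linear size.

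\section{Covering a Narrow Window}\label{sec:narrow}

In this section and the next, $k\ge2$ and
\[
\gamma=\max\{400,(\ln n)/k\},\qquad c=e^\gamma=O(n^{1/k}),\qquad\kappa=k-2.
\]
Thus $n\le c^k$. For $A\subseteq V$, let $d(w,A)=\min_{a\in A}d(w,a)$ and $I_A(y)=\{w:d(w,y)<d(w,A)\}$.

\begin{lemma}[cf.~\cite{CJMW}]\label{lem:lottery}
One can sample a nonempty set $A$ with $|A|\le\lceil c\rceil$ such that $\E|I_A(y)|\le3c^{k-1}$ for every $y$.
\end{lemma}

\begin{proof}
Let $p=\lceil c\rceil$, and give every vertex weight $1$. For $j=1,\dots,M$, where $M=p\lceil\log_2n\rceil$, form $A_j$ from $p$ independent samples drawn in proportion to the weights. Then multiply the weight of each $y$ by $1+|I_{A_j}(y)|/n$.

By symmetry, one further sample is strictly closer to a given $w$ than all $p$ samples with probability at most $1/(p+1)$. So each round multiplies the expected total weight by at most $1+1/p$. The final weight of $y$ is at least $2^{\sum_j|I_{A_j}(y)|/n}$. By Jensen's inequality,
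\[
\E\sum_j|I_{A_j}(y)|/n\le\log_2\bigl(ne^{M/p}\bigr)\le3M/p.
\]
Output $A_j$ for a uniformly random $j$.
\end{proof}

We sample $A$ once, independently of all families of cycles below. The \emph{top trees} are the tree-pairs $T(a,V)$ for $a\in A$. If $d(u,a)\le(k-1)d(u,v)$, then $T(a,V)$ covers $C_{uv}$, since a detour from $u$ to $a$ adds at most $d(u,a)$ in each direction.

\begin{proposition}\label{prop:narrow}
Let $\cW$ be a family of cycles, and let $0\le J\le\kappa$ be an integer with $J|C|\le(k-\frac32)|C'|$ for all $C,C'\in\cW$. Put $q=c^{(k-1)/(J+1)}$. Then $\cW$ is covered by the top trees and a random collection of tree-pairs. In this collection, vertices on cycles of $\cW$ have expected overlap $O(q)$, and other vertices have overlap $0$.
\end{proposition}

\subsection{Construction}

For each $C_{uv}\in\cW$, call one endpoint $u$ its \emph{anchor}. Discard the cycle if $d(u,A)\le(k-1)|C_{uv}|$. Otherwise create three \emph{demands}. They share this cycle and anchor, and their \emph{bodies} are $P_{uv}$, $P_{vu}$ and $C_{uv}$. While demands remain, do the following.
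\begin{enumerate}
\item Choose a remaining demand whose cycle is longest. Let $s$ be that length and $w$ the anchor.
\item Let $B_0=\{w\}$. Obtain $B_{i+1}$ from $B_i$ by adding every cycle of a remaining demand that meets $B_i$.
\item Draw $j\in\{0,\dots,J\}$ with $\Pr[j\ge i]=q^{-i}$ for $0\le i\le J$.
\item Remove every demand whose \emph{body} meets $B_j$. Output $T(w,Y)$, where $Y$ is the union of $B_j$ and these bodies.
\end{enumerate}
An anchor lies on the bodies of all its demands, so no vertex serves as $w$ twice.

\subsection{Stretch}

Every vertex of $B_j$ is within roundtrip distance $js$ of $w$ in $G[B_j]$. For a removed demand whose cycle has length $r$, we have $js\le(k-\frac32)r$. Lemma~\ref{lem:route}(a) gives $k$-strong stretch when the body is a path. Lemma~\ref{lem:route}(b) gives roundtrip stretch $2k-1$ when the body is the whole cycle.

\subsection{Overlap}

Fix $y$ and an iteration, and let $h$ be least with $y\in B_h$, or $h=\infty$ if there is none. Put $\tau=h$ if $y$ lies on a remaining body, and $\tau=h+1$ otherwise. In both cases $y\in Y$ implies $j\ge\tau-1$.

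The event $j\ge\tau$ occurs in at most two iterations. In the first case, it removes every body containing $y$. In the second case it means $y\in B_{j-1}$. Then every remaining cycle through $y$ lies in $B_j$, and all demands with such a cycle are removed.

If $\tau\le J$, then $\Pr[j\ge\tau-1]\le q\Pr[j\ge\tau]$. These iterations therefore contribute at most $2q$ to the expected overlap. If $\tau=J+1$, then $y\in Y$ has probability at most $q^{-J}$, and
\[
d(w,y)\le(J+1)s\le(k-1)s<d(w,A),
\]
so $w\in I_A(y)$. These iterations contribute at most $q^{-J}\E|I_A(y)|\le3q$. Larger values of $\tau$ contribute nothing. This proves Proposition~\ref{prop:narrow}. \qed

\section{The Tree Cover}\label{sec:cover}

Assume for now that $k\ge3$, so that $\kappa\ge1$.

\subsection{Construction}

A \emph{pass} receives a family $\cC$ of cycles of positive length and parameters $\mu_1>0$, $\Lambda\ge2$ and $\eps\in[2/\kappa,3]$. It draws a uniformly random order $\pi$ of $V$, and starts with an empty set $U(z)$ for each vertex $z$. Step $i=1,2,\dots$ uses $\mu_i=\mu_1(1+\eps)^{i-1}$ and does the following.
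\begin{enumerate}
\item Move all cycles with $\mu_i|C|>\Lambda$ from $\cC$ to the \emph{window} $\cW_i$. Let $\cC_i$ be the family that remains.
\item Apply Section~\ref{sec:shift} to $\cC_i$ with $\ell(C)=|C|$, $\mu=\mu_i$, and fresh shifts. Denote the resulting functions by $D_i,F_i,Z_i$.
\item For each center $w$, let $f_i(w)$ be the $\pi$-first vertex of $\{z:D_i(w,z)\le1/\mu_i\}$. Add to $U(f_i(w))$ all cycles with center $w$, together with a shortest chain from $w$ to $f_i(w)$.
\item Delete every $C\in\cC_i$ whose center $w$ satisfies $D_i(w,C)+1/\mu_i\le\kappa|C|$. The other cycles of $\cC_i$ \emph{survive} step $i$.
\end{enumerate}
Once $\cC$ is empty, output $T(z,U(z))$ for every nonempty $U(z)$. We always choose $\mu_1$ so that $\cW_1$ is empty. Hence lengths within one window differ by a factor of at most $1+\eps$. The order $\pi$ has no effect on the families $\cC_i$.

\subsection{Stretch}

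Suppose that $C$, with center $w$, is deleted in step $i$, and let $z=f_i(w)$. By Lemma~\ref{lem:shift}(a), $U(z)$ contains $C$, a shortest chain from $w$ to $C$, and the chain from $w$ to $z$. So some vertex of $C$ is within roundtrip distance $(k-2)|C|$ of $z$ in $G[U(z)]$. By Lemma~\ref{lem:route}(b), $C$ is covered. Thus a pass covers every cycle that it does not put in a window.

\subsection{Overlap}

Fix a vertex $y$, and write $Z_i=Z_i(y)$ and $Z_0=n$. Since $\mu_i$ and $D_i$ never decrease, $n=Z_0\ge Z_1\ge\dots\ge1$.

Let $\Lambda_i$ be the maximum of $2$ and the numbers $\mu_i|C|$ with $y\in C\in\cC_i$. Call $w$ \emph{competitive} in step $i$ if $\sigma_w(y)\ge F_i(y)-\Lambda_i$. If $y$ is added to $U(f_i(w))$ on behalf of $w$, then $w$ is competitive. For a cycle with center $w$, this is Lemma~\ref{lem:shift}(b). For the chain to $f_i(w)$, we have $\sigma_w(y)\ge\theta_w-1$ and $F_i(y)\le F_i(w)+1=\theta_w+1$. By Lemma~\ref{lem:shift}(c), conditioned on the earlier steps,
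\begin{equation}\label{eq:comp}
\Pr[w\text{ is competitive}]\le e^{\Lambda_i}\,e^{-\mu_iD_i(w,y)}/Z_i.
\end{equation}
In particular, step $i$ has at most $e^{\Lambda_i}$ competitive vertices in expectation. The next lemma shows that $\Lambda_i$ is rarely large.

\begin{lemma}\label{lem:survive}
Let $\nu(\lambda)$ be the expected number of steps $i$ in which some cycle $C\ni y$ with $\mu_i|C|\ge\lambda$ survives. If $\Delta:=\eps(\kappa\lambda-1)/16-1\ge1$, then
\[
\nu(\lambda)=O\!\left(1+\frac{\max\{0,\ln n+1-\kappa\lambda\}+e^{-\Delta/2}\ln n}{\Delta}\right).
\]
\end{lemma}

\begin{proof}
Condition on the steps before $i$, and let $p_i$ be the probability of the event in step $i$. Write $x_w=\mu_iD_i(w,y)$. Suppose that such a cycle $C$ survives with center $w$, and let $t=\mu_iD_i(w,C)$. Then
\[
t>\kappa\mu_i|C|-1,\qquad t\le x_w\le t+\mu_i|C|,\qquad\theta_w-t\ge F_i(y).
\]
The first two relations give $x_w>\kappa\lambda-1$ and
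\[
t\ge t_w:=\max\Bigl\{\kappa\lambda-1,\ \frac{\kappa}{\kappa+1}x_w-1\Bigr\}.
\]
Let $S=\{w:\kappa\lambda-1<x_w<\infty\}$. For $w\in S$ we have $t_w\le x_w$, so Lemma~\ref{lem:shift}(c) gives $p_i\le\sum_{w\in S}e^{-t_w}/Z_i$. The first term in $t_w$ yields
\begin{equation}\label{eq:p1}
p_i\le ne^{1-\kappa\lambda}/Z_i.
\end{equation}

Since $\kappa\eps\ge2$ and $\eps\le3$,
\[
\frac{\kappa}{\kappa+1}-\frac1{1+\eps}=\frac{\kappa\eps-1}{(\kappa+1)(1+\eps)}\ge\frac{\eps}{16}.
\]
So for $w\in S$ the second term gives $t_w\ge x_w/(1+\eps)+\Delta$. For such $w$ we also have $x_w-x_w/(1+\eps)\ge\eps x_w/4\ge1$, whence $e^{-x_w}\le\frac12e^{-x_w/(1+\eps)}$. As $Z_{i-1}\ge\sum_we^{-x_w/(1+\eps)}$, it follows that $\sum_{w\in S}e^{-x_w/(1+\eps)}\le2(Z_{i-1}-Z_i)$. Therefore
\begin{equation}\label{eq:p2}
p_i\le2e^{-\Delta}(Z_{i-1}/Z_i-1).
\end{equation}

We now bound $\sum_ip_i$ for every outcome of the pass. Place step $i$ in \emph{band} $j=\lfloor2\ln Z_i/\Delta\rfloor$. By~\eqref{eq:p1}, the first step of band $j$ contributes at most $\min\{1,ne^{1-\kappa\lambda-j\Delta/2}\}$. These terms sum to $O(1+\max\{0,\ln n+1-\kappa\lambda\}/\Delta)$. For the other steps of one band, the ratios $Z_{i-1}/Z_i$ are at least $1$ and have product at most $e^{\Delta/2}$. By~\eqref{eq:p2}, these steps contribute at most $2e^{-\Delta/2}$ together. There are at most $1+2\ln n/\Delta$ bands.
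\end{proof}

We use two kinds of passes. The first reduces the problem to windows of constant ratio.

\begin{proposition}\label{prop:first}
Run a pass with $\eps=3$, $\Lambda=\gamma/2$ and $\mu_1=1/\max_{C\in\cC}|C|$. Then each vertex has expected overlap $O(c+\log n)$, and lies on cycles of $O(1)$ windows in expectation.
\end{proposition}

\begin{proof}
For $\lambda\ge16$ we have $\Delta\ge\kappa\lambda/9$. Since $\ln n\le3\gamma\kappa$, Lemma~\ref{lem:survive} gives $\nu(\lambda)=O(1+\gamma/\lambda)$. A cycle in $\cW_i$ survived step $i-1$ with $\mu_{i-1}|C|>\gamma/8$. So $y$ meets at most $\nu(\gamma/8)=O(1)$ windows in expectation.

Likewise, the expected number of steps with $\Lambda_i>64$ is at most $\nu(16)=O(\gamma)$. By~\eqref{eq:comp}, they contribute $O(\gamma e^{\gamma/2})=O(c)$ to the overlap. It remains to count the roots $f_i(w)$ of competitive vertices $w$ in steps with $\Lambda_i\le64$. Again write $x_w=\mu_iD_i(w,y)$.

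\emph{Vertices with $x_w>1/2$.} Since $Z_{i+1}\le\sum_we^{-4x_w}$, we have $\sum_{w:x_w>1/2}e^{-x_w}\le2(Z_i-Z_{i+1})$. By~\eqref{eq:comp}, the expected number of these competitive vertices, over all steps, is at most
\[
2e^{64}\,\E\sum_i(1-Z_{i+1}/Z_i)\le2e^{64}\,\E\sum_i\ln(Z_i/Z_{i+1})\le2e^{64}\ln n.
\]

\emph{Vertices with $x_w\le1/2$.} Let $K_0=V$ and $K_i=\{z:D_i(y,z)\le1/(2\mu_i)\}$. The set from which $f_i(w)$ is chosen contains $K_i$ and is contained in $K_{i-1}$. Call step $i$ \emph{stable} if the $\pi$-first vertex of $K_{i-1}$ lies in $K_i$. In a stable step, all these roots equal the $\pi$-first vertex of $K_i$, and that vertex changes only in unstable steps.

Given all the shifts, step $i$ is unstable with probability $1-|K_i|/|K_{i-1}|$, and these probabilities sum to at most $\ln n$. The sets $K_{i-1},K_i$ are determined before the shifts of step $i$ are drawn. Hence~\eqref{eq:comp} bounds the expected number of distinct roots by $1+(1+e^{64})\ln n$.
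\end{proof}

The second kind of pass covers one such window.

\begin{proposition}\label{prop:window}
Let $\cW$ be a family of cycles with lengths in $(\rho/4,\rho]$. Then $\cW$ is covered by the top trees and a random collection of tree-pairs. In this collection, vertices on cycles of $\cW$ have expected overlap $O(c)$, and other vertices have overlap $0$.
\end{proposition}

\begin{proof}
Run a pass on $\cW$ with $\eps=\max\{2/\kappa,1/\gamma\}$, $\Lambda=\gamma$ and $\mu_1=\gamma/(2\rho)$. It uses only vertices on cycles of $\cW$. It ends by the time $\mu_i\ge8\mu_1$, that is, after $O(1/\eps)=O(\gamma)$ steps. So the steps with $\Lambda_i\le\gamma/2$, including the first, contribute $O(\gamma e^{\gamma/2})=O(c)$.

For an integer $0\le a\le\gamma/2$, let $\lambda_a=\max\{\gamma-a-1,\gamma/2\}/(1+\eps)$. Then $\gamma/6\le\lambda_a\le\gamma$. As $\eps\kappa\ge2$ and $\gamma\ge400$, the corresponding $\Delta$ is at least $\eps\kappa\gamma/400\ge\gamma/200$. Using also $\eps\gamma\ge1$, we get
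\[
\ln n+1-\kappa\lambda_a\le2\gamma+1+\kappa(a+1)+\eps\kappa\gamma=O((a+1)\Delta),
\]
and $e^{-\Delta/2}\ln n/\Delta=O(\gamma e^{-\gamma/400})=O(1)$. By Lemma~\ref{lem:survive}, $\nu(\lambda_a)=O(a+1)$.

If $\max\{\gamma-a-1,\gamma/2\}<\Lambda_i\le\gamma-a$, then a cycle $C\ni y$ with $\mu_{i-1}|C|\ge\lambda_a$ survived step $i-1$. So the remaining steps contribute
\[
\sum_{a\ge0}O(a+1)\,e^{\gamma-a}=O(c).
\]
For the same reason, $y$ meets at most $\nu(\lambda_0)=O(1)$ of the new windows in expectation.

We cover each new window by Proposition~\ref{prop:narrow}. If $\eps=2/\kappa$, split it into four families of length ratio at most $1+1/(2\kappa)$, and take $J=\kappa$. Then $q=c$. Otherwise $\eps=1/\gamma$ and $\kappa>2\gamma$. Take $J=\lfloor\kappa/(1+\eps)\rfloor$, so that $q\le\exp((\gamma+1)(1+1/\kappa))\le e^2c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
For $k=1$, take $T(w,V)$ for every $w$. For $k\ge2$, include the top trees. Also include one tree-pair $T(w,Y)$ for each class $Y$ of vertices at mutual roundtrip distance $0$. This covers the cycles of length $0$ and adds $1$ to each overlap.

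For $k=2$, apply Proposition~\ref{prop:narrow} with $J=0$ to all other cycles. For $k\ge3$, apply Proposition~\ref{prop:first} to them, and Proposition~\ref{prop:window} to each resulting window. The expected overlap is $O(c+\log n)$.

For the running time, we may cap $k$ at $\lceil\ln n\rceil+2$. A step in which all remaining cycles have $\kappa\mu_i|C|<1$ removes no cycle and can be skipped. Each cycle accounts for $O(\log(k\gamma))$ of the other steps of the first pass, so the time is polynomial.
\end{proof}

\section{Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) Let $V=\{1,\dots,n\}$, with an edge of weight $0$ from $i$ to $i+1$ for each $i<n$. For every dyadic interval $X=[a,b]$ of size $2^j\ge2$, add an edge from $b$ to $a$ of weight $(2k)^j$.

Fix such an $X$. Let $v$ be the last vertex of its left half and let $u=v+1$. Then $\dist_G(u\to v)=d(u,v)=(2k)^j$. Under either guarantee, some tree-pair $T_X$ contains a path from $u$ to $v$ of length less than $(2k)^{j+1}$. This path must use the edge of a dyadic interval containing both $u$ and $v$, and only $(b,a)$ is light enough. Forward edges advance by one, so the path visits all of $X$.

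The root of $T_X$ lies in $X$. Suppose not. Every edge leaving $X$ starts at $b$, so an in-tree containing $b$ must use such an edge at $b$, and cannot contain $(b,a)$. Every edge entering $X$ ends at $a$, so the out-tree cannot contain $(b,a)$ either. This is a contradiction.

Hence the intervals $X$ sharing one tree-pair $T$ are nested, and their sizes sum to at most $2|V(T)|$. The sizes of all the intervals sum to $n\log_2n$, so $\sum_T|V(T)|\ge\frac12n\log_2n$.

(b) Replace each edge by two opposite arcs of weight $1$. If the cover contains neither arc between adjacent vertices $u,v$, then its paths have length at least $2k$ in each direction. This violates both (i) and (ii). So the cover has at least $m$ arcs, while a tree-pair $T$ has fewer than $2|V(T)|$.
\end{proof}

\section{Optimal Roundtrip Spanners}\label{sec:spanner}

For $k\le\ln n/\ln\ln n$, Theorem~\ref{thm:spanner} follows by taking the union of the tree-pairs in Theorem~\ref{thm:cover}. Replacing $k>\ln n$ by $\lfloor\ln n\rfloor$ changes $n^{1/k}$ by a constant factor. So we assume that $\ln n/\ln\ln n<k\le\ln n$ and that $n$ exceeds a large absolute constant.

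\subsection{Contraction}

A \emph{$\rho$-component} is a connected component of the graph that joins $x,y$ whenever $d(x,y)\le\rho$. Given $\Gamma>1$ and an integer $b\ge1$, define $G_i$ for $i\in\mathbb Z$ as follows. Contract every $\Gamma^{i-b}$-component of $G$ to a \emph{node}, and keep only the nodes that share their $\Gamma^{i+1}$-component with another node.

\begin{lemma}\label{lem:contract}
We have $\sum_i|V(G_i)|\le2(b+1)|V|$. Moreover, there is a subgraph $H_0$ with at most $2|V|$ edges such that $\dist_{H_0}(x\to y)\le|K|\rho$ whenever $x,y$ lie in one $\rho$-component $K$.
\end{lemma}

\begin{proof}
If $m(\rho)$ is the number of $\rho$-components, then $|V(G_i)|\le2(m(\Gamma^{i-b})-m(\Gamma^{i+1}))$, and the sum telescopes. For $H_0$, start from singletons and let $\rho$ grow. When $j$ components merge, their union is strongly connected by edges of weight at most $\rho$. Add $2(j-1)$ such edges, forming an in-tree and an out-tree on the $j$ components. Every $\rho$-component is then strongly connected in $H_0$ by edges of weight at most $\rho$.
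\end{proof}

Using $H_0$, a simple path in $G_i$ \emph{lifts} to a walk in $G$. The extra length is at most $\Gamma^{i-b}$ times the number of vertices in the nodes of the path. This reduces Theorem~\ref{thm:spanner} to a bounded range of distances.

\begin{proposition}\label{prop:range}
Let $n$ be large and $\ln n/(2\ln\ln n)\le k\le\ln n$. Every directed graph with $n'\le n$ vertices has a subgraph with $O(n^{1/k}n')$ edges that gives $k$-strong stretch to all pairs with $1<d(u,v)\le2n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
Take $\Gamma=n$ and $b=2$. Lifting a path of $G_i$ costs at most $n^{i-1}$. So a pair with $n^i<d(u,v)\le n^{i+1}$ has roundtrip distance in $(n^i/2,n^{i+1}]$ in $G_i$, and its distances do not increase. Apply Proposition~\ref{prop:range} with parameter $k-1$ to each rescaled $G_i$, and add $H_0$. Lifting adds less than $d(u,v)$, so the stretch is $k$-strong. Pairs with $d(u,v)=0$ are handled by $H_0$. The size is $O(n^{1+1/(k-1)})$, which is $O(n^{1+1/k})$ in this range of $k$.
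\end{proof}

The rest of the section proves Proposition~\ref{prop:range}. Now $G$ denotes its graph, which we may take to be strongly connected.

\subsection{Clusters and Groups}

Set $c=n^{1/k}$, $\beta=(\ln c)/5$, $L=10^5\ln\ln n$ and $N=e^L$. Then $\frac15\le\beta\le\frac25\ln\ln n$.

For each \emph{scale} $t=1,\dots,\lceil\log_22n\rceil+1$, apply Section~\ref{sec:shift} to all cycles of length at most $2^t$, with nominal length $1$ and $\mu=\beta$. All scales use the \emph{same} shifts. Write $h_t$ for the chain distance, and $F_t,Z_t$ for the corresponding functions. Then $h_t$ is the number of hops in the graph joining vertices with $d(x,y)\le2^t$. Hence $h_{t+1}\le\lceil h_t/2\rceil$ and $F_{t+1}\ge F_t$.

A cycle is \emph{active} at scale $t$ if its value is at least $L+\beta$. For each $w$ with $F_t(w)=\theta_w\ge L$, the \emph{cluster} $Y(w,t)$ consists of $w$ and all active cycles with center $w$. The score of $w$ at any $z\in Y(w,t)$ is at least $\max\{L,F_t(z)-\beta\}$. In particular, $h_t(w,z)\le\theta_w/\beta$.

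Let $t(z)$ be the first scale with $F_t(z)\ge L$, or $\infty$ if there is none. The \emph{group} $X(w,t)$ consists of the vertices $z$ with $t(z)=t$ whose winner at scale $t$ is $w$. Groups are disjoint, and we consider only nonempty ones. Also $X(w,t)\subseteq Y(w,t)$. Indeed, for a member $z\ne w$, the last cycle of a shortest chain from $w$ to $z$ has value $F_t(z)+\beta$ and center $w$.

At scale $t$, a vertex $z$ and its group are \emph{old} if $t(z)\le t-18$. Other vertices are \emph{fresh}.

\begin{lemma}\label{lem:good}
The shifts can be fixed so that the following hold for all $y,t$ and all $j,s\ge0$.
\begin{enumerate}
\item[(a)] $\max_w\theta_w\le2\ln n=10\beta k$, and $\sum_we^{\theta_w}\le n'\ln^2n$.
\item[(b)] $|\{z:h_t(y,z)\le j\}|\le10\,e^{F_t(y)+\beta j}\ln n$.
\item[(c)] At most $e^s\ln^2n$ vertices have score at least $F_t(y)-s$ at $y$.
\item[(d)] The total number of fresh vertices, summed over all clusters, is $O(cn')$.
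\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Pr[\theta_w>x]\le e^{-x}$, the first part of (a) fails with probability at most $1/n$. The second follows with probability $1-o(1)$ from Markov's inequality, since $\E\min\{e^{\theta_w},n^2\}\le1+2\ln n$.

We have $\Pr[F_t(y)\le x]=\exp(-Z_t(y)e^{-x})$. So with probability $1-o(1)$, all $y,t$ satisfy $F_t(y)\ge\ln Z_t(y)-\ln(10\ln n)$. This gives (b). The number of scores at least $\ln Z_t(y)-\ln(10\ln n)-s$ is a sum of independent indicators with mean at most $10e^s\ln n$. Chernoff bounds for the integers $0\le s\le\lceil\ln n\rceil$ give (c) with probability $1-o(1)$.

For (d), fix $z$ and $0\le i<18$. Suppose that $z\in Y(w,t(z)+i)$, and increase $\theta_w$ by $\beta$. If $t(z)$ is unchanged, then $w$ now wins at $z$ at scale $t(z)+i$. If $t(z)$ decreases, then $w$ wins at $z$ at the new scale $t(z)$. The density $f$ of a shift satisfies $f(x)\le e^\beta f(x+\beta)$. Hence $\Pr[z\in Y(w,t(z)+i)]$ is at most $e^\beta$ times the sum of the probabilities of these two winning events. Summing over $w$ gives at most $2e^\beta$. By Markov's inequality, (d) holds with probability at least $1/2$.
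\end{proof}

By (b), $|Y(w,t)|\le e^{3\theta_w}$. Give the group $X=X(w,t)$ the \emph{weight} $\omega_X=\max\{|X|,e^{\theta_w}\}$. Then
\begin{equation}\label{eq:weights}
N\le e^{\theta_w}\le\omega_X\le e^{3\theta_w},\qquad\sum_X\omega_X=O(n'\ln^3n).
\end{equation}

We classify a cycle with $2^{t-1}<|C|\le2^t$ at its own scale $t$. It is \emph{low} if it is not active. An active cycle with center $w$ is \emph{distant} if $h_t(w,C)>k/100$, and \emph{regular} otherwise.

\subsection{Distant and Low Cycles}

\begin{lemma}
There is a subgraph with $O(cn')$ edges that gives $k$-strong stretch to the pairs of all distant and low cycles.
\end{lemma}

\begin{proof}
Let $y$ lie on a distant cycle of scale $t$ with center $w$, and put $h=h_t(w,y)>k/100$. Then
\[
F_{t+1}(y)\ge\theta_w-\beta(h+1)/2\ge F_t(y)+\beta(h-3)/2\ge F_t(y)+\beta k/300.
\]
Since $F_t(y)>0$ and no score exceeds $10\beta k$, this happens at $O(1)$ scales for each $y$. Apply Proposition~\ref{prop:window} to the distant cycles of each scale. With the top trees, this uses $O(cn')$ edges in expectation.

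Now let $a=\lceil L/\beta\rceil=O(\ln\ln n)$. If $y$ lies on a low cycle of scale $t$, then $F_t(y)<L+\beta$, and Lemma~\ref{lem:good}(b) gives
\begin{equation}\label{eq:low}
|\{z:h_t(y,z)\le2a+1\}|\le N^5\le c^a.
\end{equation}
Apply Lemma~\ref{lem:contract} with $\Gamma=\sqrt k$ and a constant $b$ such that $\Gamma^b\ge2N^5$, and include $H_0$. Fix $i$, and consider the low cycles with $\Gamma^i<|C|\le\Gamma^{i+1}$.

A node met by such a cycle at $y$ has at most $N^5$ vertices. Otherwise, more than $N^5$ of its vertices would lie within roundtrip distance $N^5\Gamma^{i-b}<|C|$ of $y$, contradicting~\eqref{eq:low}. So the node has roundtrip diameter at most $\Gamma^i$, and the cycle maps to a closed walk in $G_i$.

While these cycles remain, take a longest one, of length $s$ and scale $t$. Choose a vertex $y$ on it, with node $w$. Let $B_0=\{w\}$, and obtain $B_{j+1}$ by adding the nodes of all remaining cycles that meet $B_j$. Every vertex $z$ in a node of $B_a$ has $h_t(y,z)\le2a+1$. By~\eqref{eq:low}, some $j<a$ satisfies $|B_{j+1}|\le c|B_j|$. Add the tree-pair $T(w,B_{j+1})$ of $G_i$, and discard the cycles that meet $B_j$.

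Charge the added edges to the nodes of $B_j$, which lie on no remaining cycle afterwards. The total is at most $2c\sum_i|V(G_i)|=O(cn')$. A discarded cycle has length $r>s/\Gamma$. By the argument of Lemma~\ref{lem:route}(b), and after lifting the two tree paths, its additive error is at most
\[
r+js+2N^5\Gamma^{i-b}\le(2+a\sqrt k)r\le(k-1)r.\qedhere
\]
\end{proof}

\subsection{Construction for Regular Cycles}

For a subgraph $H$, define the \emph{excess} $\ex_H(x,y)=\dist_H(x\to y)+\dist_G(y\to x)$. It satisfies the triangle inequality, and~\eqref{eq:strong} says exactly that $\ex_H(u,v)\le k\,d(u,v)$. We process the clusters in increasing order of scale. For each $z\in Y(w,t)$ we will ensure that
\begin{equation}\label{eq:inv}
\max\{\ex_H(w,z),\ex_H(z,w)\}\le2^t\Bigl(h_t(w,z)+\frac{\theta_w}{100\beta}\Bigr).
\end{equation}
This suffices. If $C_{uv}$ is regular, of length $r>2^{t-1}$, then routing through its center gives
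\[
\ex_H(u,v)\le2\cdot2r\,(k/100+1+k/10)\le kr.
\]

We describe how to obtain the bound on $\ex_H(w,z)$. The other bound comes from the same procedure on the reversed graph, which at most doubles the size. Write $Y=Y(w,t)$ and $h(z)=h_t(w,z)$.

By Lemma~\ref{lem:shift}(a), each $z\in Y$ is reached from $w$ by a chain of at most $h(z)+1$ cycles contained in $Y$. Fix a walk $Q_z$ from $w$ to $z$ that follows one arc of each of these cycles, with $Q_w$ empty.

For each old group $X$ that meets $Y$, choose a \emph{representative} $z_X\in X\cap Y$ minimizing $h$. Give $X$ the \emph{rank} $R_X=\omega_X^{3/4}/U_X$, where the $U_X$ are independent and uniform in $(0,1)$. Let $M$ be the total weight of these groups.

For each such $X$, we select a \emph{suffix} of $Q_{z_X}$. If $R_X\ge M$, select the whole walk. Otherwise, traverse the walk backwards from $z_X$. Stop at the first vertex of an old group $X'$ with
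\[
R_{X'}\ge\omega_{X'}^{1/24}R_X,
\]
or at $w$ if there is none. Select the part traversed.

Let $H'$ consist of the current $H$, the selected suffixes, and all edges of $G[Y]$ that enter a fresh vertex. Add to $H$ a shortest-path out-tree of $H'$ rooted at $w$.

\subsection{Stretch}

\begin{lemma}
The construction satisfies~\eqref{eq:inv}, for every choice of the ranks.
\end{lemma}

\begin{proof}
We use induction on $t$. It is enough to bound $\err(z)=\ex_{H'}(w,z)-2^th(z)$. Note that $\err(w)=0$. We use two inequalities.

First, suppose that $z'$ lies on the $i$-th arc of $Q_z$ and that the part of $Q_z$ after $z'$ is in $H'$. Then $h(z')\le i$, so this part has at most $h(z)-h(z')+2$ arcs. An arc of a cycle of length at most $2^t$ has excess at most $2^t$. Hence
\begin{equation}\label{eq:e1}
\err(z)\le\err(z')+2\cdot2^t.
\end{equation}
Second, by induction and~\eqref{eq:weights}, any two vertices of an old group $X$ have excess at most $3\cdot2^{t-18}\ln\omega_X/\beta$ in $H$. Since $z_X$ minimizes $h$, every $z\in X\cap Y$ satisfies
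\begin{equation}\label{eq:e2}
\err(z)\le\err(z_X)+3\cdot2^{t-18}\ln\omega_X/\beta.
\end{equation}

If $z$ is fresh, apply~\eqref{eq:e1} with $z'$ the last old vertex of $Q_z$, or $w$ if there is none. From an old vertex, alternately pass to its representative using~\eqref{eq:e2}, and to the start of the representative's suffix using~\eqref{eq:e1}. Ranks strictly increase, so we reach $w$ after visiting some groups $X_0,\dots,X_m$.

If $m\ge1$, then $R_{X_0}\ge1$, $R_{X_{m-1}}<M$, and $R_{X_i}\ge\omega_{X_i}^{1/24}R_{X_{i-1}}$ for $i\ge1$. Each weight is at most $M$. So in all cases $\sum_{i=0}^m\ln\omega_{X_i}\le26\ln M$.

To bound $M$, let an old group $X(w',t')$ meet $Y$ at a vertex $x$. Then $h_t(w',x)\le(\theta_{w'}/\beta+1)/2$, and so
\[
(\theta_{w'}-\beta)/2\le F_t(x)\le\theta_w+\beta.
\]
Hence $\theta_{w'}\le3\theta_w$. By~\eqref{eq:weights}, $M\le|Y|e^{9\theta_w}\le e^{12\theta_w}$.

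Thus $\sum_i\ln\omega_{X_i}\le312\theta_w$, and $m+1\le312\theta_w/L$. Since $\theta_w\ge L$ and $\beta/L\le4\cdot10^{-6}$,
\[
\err(z)\le2^t\,\frac{\theta_w}{\beta}\Bigl(\frac{936}{2^{18}}+\frac{626\beta}{L}\Bigr)\le2^t\,\frac{\theta_w}{100\beta}.\qedhere
\]
\end{proof}

\subsection{Size}

\begin{lemma}
The construction adds $O(cn')$ edges in expectation.
\end{lemma}

\begin{proof}
Each out-tree has at most one edge entering a given vertex. By Lemma~\ref{lem:good}(d), $O(cn')$ edges are added that enter a fresh vertex. Every other added edge lies on a suffix and enters an old vertex.

An arc of a cycle splits into at most three of the chosen shortest paths. So each suffix splits into $O(\ln n)$ of them, which we call \emph{pieces}. Say that a walk \emph{enters} a group if one of its edges ends in the group while the group is old. Let $p_X$ be the number of pieces that enter $X$, over all clusters.

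We first apply Bodwin's argument~\cite{Bod}. Three pieces arrive by three distinct edges at no more than one vertex. Indeed, if they did so at two vertices, two of the pieces would visit these vertices in the same order. By consistency, they would arrive at the later vertex by the same edge.

Let $\deg(z)$ be the number of distinct edges by which the $p_X$ pieces arrive at $z\in X$. Then $\sum_{z\in X}\binom{\deg(z)}3\le\binom{p_X}3$, and so $\sum_{z\in X}\max\{0,\deg(z)-2\}^3\le p_X^3$. H\"older's inequality gives
\[
\sum_{z\in X}\deg(z)\le2|X|+\omega_X^{2/3}p_X.
\]
Groups are disjoint, so it remains to show that $\E\sum_X\omega_X^{2/3}p_X=O(n')$.

Fix a cluster and the suffix of one group $X$, and condition on $R_X=R<M$. Every other old group $X'$ on the walk satisfies the stopping condition independently, with probability $\min\{1,\omega_{X'}^{17/24}/R\}$. The suffix enters $X'$ only if the backward traversal reaches $X'$ and does not stop there. The traversal stops at most once, so the expected sum of the stopping probabilities over the groups reached is at most $1$. Therefore the expected sum of $\omega_{X'}^{17/24}$ over the groups $X'\ne X$ entered is at most $R$.

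If $R\ge M$, this sum is at most $M$. The group $X$ itself contributes at most $\min\{R,M\}$. Removing the conditioning, and using $\omega_{X'}\ge N$ and $\ln M=O(\ln n)$,
\begin{equation}\label{eq:suffix}
\E\sum_{X'\text{ entered}}\omega_{X'}^{2/3}\le2N^{-1/24}\,\E\min\{R_X,M\}=O\bigl(N^{-1/24}\omega_X^{3/4}\ln n\bigr).
\end{equation}

Finally, we count the suffixes of a group $X=X(w',t')$. It has one for each cluster of scale $t\ge t'+18$ that meets it. At such a scale, $X$ has diameter at most $2^{-17}\theta_{w'}/\beta+1$ in $h_t$. Fix $z_0\in X$. If $Y(w,t)$ meets $X$, then the score of $w$ at $z_0$ is at least $F_t(z_0)-3\beta-\theta_{w'}/4$. By Lemma~\ref{lem:good}(c), there are at most $\omega_X^{1/4}\ln^4n$ such clusters at each of the $O(\ln n)$ scales.

Combining this count with~\eqref{eq:suffix}, the $O(\ln n)$ pieces per suffix, and~\eqref{eq:weights},
\[
\E\sum_X\omega_X^{2/3}p_X=O\bigl(N^{-1/24}\ln^7n\bigr)\sum_X\omega_X=O\bigl(n'N^{-1/24}\ln^{10}n\bigr)=O(n').\qedhere
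\]
\end{proof}

The subgraphs for low, distant and regular cycles together prove Proposition~\ref{prop:range}, and hence Theorem~\ref{thm:spanner}.

\end{document}
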